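\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate,hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem*{theo*}{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{vide}[prop]{}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{prop}

\newcommand{\V}{\mathcal{V}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
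\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Dd}{\mathsf{D}}
\newcommand{\Ll}{\mathsf{L}}
\newcommand{\Pol}{\mathsf{P}}
\newcommand{\RG}{\mathbb{R}\underline{\Gamma}^{\dag}}
\newcommand{\hdag}{{}^{\dag}}
\newcommand{\Ddag}{\D^{\dag}_{\PP,\Q}}
\newcommand{\Dlog}{\D^{\dag}_{\PP^{\sharp},\Q}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\riso}{\overset{\sim}{\longrightarrow}}

\begin{document}

\title{The Kashiwara--Malgrange filtration of arithmetic $\D$-modules,\\ coherent logarithmic lattices and $b$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\PP$ be a smooth formal scheme over a complete discrete valuation ring of mixed characteristic $(0,p)$ with perfect residue field, let $\ZZ$ be a smooth divisor, and put $\PP^\sharp=(\PP,\ZZ)$. We prove that every overholonomic $F$-$\Ddag$-module, however wild its ramification, has a canonical Kashiwara--Malgrange filtration along $\ZZ$. Its steps are coherent over the logarithmic ring $\Dlog$, its jumps lie in $\Z_{(p)}$, it commutes with proper direct images, and its graded pieces compute the tame nearby cycles. This yields $b$-functions in Berthelot's theory and determines the logarithmic direct images of log-isocrystals with nilpotent residues. The classical axioms do not characterize the filtration. We replace exhaustiveness by a condition on the quotients, expressed in the category of inductive systems.
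\end{abstract}

\tableofcontents

\section*{Introduction}

Fix a complete discrete valuation ring $\V$ of mixed characteristic $(0,p)$ with perfect residue field, and a smooth formal $\V$-scheme $\PP$. Berthelot's sheaf $\Ddag$ consists of differential operators of infinite order subject to a growth condition \cite{Be1}. Among its coherent modules, Caro singled out the overholonomic ones \cite{Ca2}. Those with a Frobenius structure include all overconvergent $F$-isocrystals and are stable under the six operations \cite{CT}.

A normal crossing divisor $\ZZ$ defines a subring $\Dlog$ of logarithmic operators. In \cite{Ca4}, Caro developed the theory of coherent inductive systems over this ring. He also noted that overcoherence loses its interest when $\ZZ$ is not empty, the obstacle being already $\O_\PP(\hdag Z)_\Q$ \cite[5.4.2]{Ca4}. This leaves open which finiteness property an overholonomic module does have over $\Dlog$.

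Over the complex numbers, for a smooth divisor $t=0$, the answer is the $V$-filtration of Kashiwara and Malgrange \cite{Ka2,Ma}, or equivalently the existence of $b$-functions. To our knowledge it has had no arithmetic counterpart. Abe and Caro point out in the introduction of \cite{AC2} that the very definition of $b$-functions is problematic, and they construct nearby cycles without them. Two things go wrong. Sections of a $\D^\dag$-module have essential singularities, so the filtration cannot be expected to be exhaustive. And without exhaustiveness, the classical axioms determine neither the filtration nor its graded pieces, even for the Dirac module (see \ref{nonunique}).

Let now $\ZZ$ be smooth, with local equation $t$, and put $\theta=t\partial_t$. We control the quotients of the filtration instead of the union of its steps. For $c\in\R$, call a logarithmic module \emph{$c$-polar} if it is locally a finite extension of modules $\G\, t^\alpha$, where $\G$ is a coherent $\Ddag$-module supported on $Z$ and $\alpha\in\Z_{(p)}\cap[c,c+1)$. These modules are not coherent over $\Dlog$, and the extensions are taken in the category of inductive systems of \cite{Be2,Ca4}.

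\begin{theo*}
Let $\M$ be an overholonomic $F$-$\Ddag$-module.
\begin{enumerate}
\item For each $c\le0$ there is a unique coherent $\Dlog$-submodule $V^c\M\subset\M$ with $c$-polar quotient.
\item These submodules are part of a decreasing filtration indexed by $\R$, functorial and exact in $\M$, with $tV^c\subset V^{c+1}$ (equality for $c>-1$) and $\partial_tV^c\subset V^{c-1}$. The module $\M$ is generated by $V^{-1}\M$.
\item The jumps lie in finitely many classes of $\Z_{(p)}/\Z$, and $\theta-\alpha$ is nilpotent on $\gr^\alpha_V\M$.
\item Each $\gr_V^\alpha\M$ is overholonomic on $\ZZ$. For $\alpha>-1$ it is the module of unipotent nearby cycles of $\M(\hdag Z)t^{-\alpha}$.
\item The filtration commutes with direct image by any proper $g\colon\PP'\to\PP$ such that $g^{-1}(\ZZ)$ is a smooth divisor.
\item Every local section $u$ of $\bigcup_cV^c\M$ satisfies an equation $b(\theta)u\in t\Dlog u$, where $b$ is a nonzero polynomial with roots in $\Z_{(p)}$.
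\end{enumerate}
\end{theo*}

The graph embedding gives the theory along an arbitrary function. We do not treat multi-filtrations along a divisor with crossings.

The proof also identifies the logarithmic direct images of \cite{Ca4}. Let $g^\sharp\colon(\Y,\T)\to(\PP,\ZZ)$ be a projective morphism from a normal crossing pair, and $\E$ a log-isocrystal with nilpotent residues. We do not assume that $g^\sharp$ is log smooth, and the multiplicities of $g^{-1}(\ZZ)$ may be divisible by $p$. Then
\begin{equation}\tag{$*$}
\H^i\bigl(g^\sharp_+\E\bigr)\riso V^0\,\H^i\bigl(g_+\E(\hdag T)\bigr).
\end{equation}
In particular the left side has no $t$-torsion and depends only on $g_+\E(\hdag T)$.

The closest earlier result is the theorem of Caro and Tsuzuki which recovers $\E(\hdag T)$ from a log-isocrystal $\E$ \cite[\S2.2]{CT}. A general $F$-isocrystal has such a lattice only after an alteration, by Kedlaya's theorem \cite{Ke4}, whereas $V^0$ exists on $\PP$ itself. Like \cite{CT} and \cite{AC2}, we use Kedlaya's theorem as Kashiwara used resolution of singularities in \cite{Ka1}. Nearby cycles were constructed in \cite{AC2,Ab} by Beilinson's method \cite{Bei}. Mebkhout and Narv\'aez-Macarro \cite{MN} obtained $p$-adic functional equations for operators of finite order. Modulo $p$, Stadnik \cite{St} and St\"abler \cite{Sta} defined $V$-filtrations for certain unit $F$-modules and Cartier modules.

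\medskip
The paper is organized as follows. The first chapter recalls the operations on inductive systems and makes two computations in one variable. The second introduces polar complexes. Its key point is the orthogonality theorem \ref{orth}, which replaces the classical uniqueness argument. It makes the existence of the filtration a local property, stable under cones, direct summands and proper direct images. The third chapter computes logarithmic direct images by a monomial and proves $(*)$. In the last chapter we prove existence in general and derive the applications.

\section*{Notations}

We write $k$ and $K$ for the residue and fraction fields of $\V$, and normalize $|p|=1/p$. Frobenius structures refer to a lifting to $\V$ of a power of the Frobenius of $k$, which we assume to exist. Formal schemes are smooth, separated and quasi-compact over $\V$, and roman letters denote special fibres.

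A \emph{pair} $\Y^\sharp=(\Y,\T)$ is a formal scheme with a relative strict normal crossing divisor. A morphism of pairs $g^\sharp\colon\Y^\sharp\to\PP^\sharp=(\PP,\ZZ)$ is a morphism $g$ such that $g^{-1}(\ZZ)$ is locally defined by a monomial in equations of the components of $\T$. It is \emph{strict} if $g^{-1}(\ZZ)=\T$. The letter $\rho$ always denotes the morphism $\PP^\sharp\to\PP$ which forgets the divisor. We write $\A^n$ for formal affine space, and $\A^{n\sharp}$ when it carries its coordinate divisor. A \emph{thick} subcategory is a full triangulated subcategory stable under direct summands.

\section{Quasi-coherent complexes with logarithmic poles}

\subsection{Reminders on inductive systems}

\begin{vide}\label{LD}
Put $\Dd(\PP^\sharp):=\underrightarrow{LD}^{\rm b}_{\Q,\rm qc}(\widehat\D^{(\bullet)}_{\PP^\sharp})$. The cohomology of its objects lies in the abelian category $\underrightarrow{LM}_\Q$, whose objects we call modules. An object vanishes if and only if its cohomology does, and this is a local condition \cite[1.2.4, 1.2.12, 1.3.3]{Ca4}.

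Coherence is also local. The functor $\varinjlim$ identifies the coherent objects with $D^{\rm b}_{\rm coh}(\Dlog)$, and
\begin{equation}\label{homlim}
\Hom(\NN,\CC)\riso\Hom_{\Dlog}(\varinjlim\NN,\varinjlim\CC)
\end{equation}
for $\NN$ coherent and $\CC$ arbitrary \cite[2.4.4, 2.5.7]{Ca4}. We make this identification throughout. Coherent objects form a thick subcategory, since idempotents split in $D^{\rm b}_{\rm coh}$. The identification respects overcoherence \cite[5.4.3]{Ca4}. If a complex is coherent over $\widehat\D^{(\bullet)}_{\PP^\sharp}(H)$ for a divisor $H$ of $P$, and its limit is $\Dlog$-coherent, then it is coherent \cite[3.5.2]{Ca4}.
\end{vide}

\begin{vide}[Operations]\label{ops}
We write $\otimes$ for the completed derived tensor product over $\O$, and $g^{\sharp*}$ for the unshifted inverse image. Thus $\rho^*$ is restriction of scalars. A complex $\CC$ is \emph{supported on} $Z$ if $\CC(\hdag Z)=0$, and \emph{localized along} $Z$ if $\CC=\CC(\hdag Z)$. We use the following facts, for which see \cite[\S\S3--5]{Ca4}, \cite{Be2} and \cite{Ca1}.
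\begin{enumerate}[(a)]
\item Direct images are transitive, satisfy $g^\sharp_+(\CC\otimes g^{\sharp*}\CC')\simeq g^\sharp_+\CC\otimes\CC'$, and commute with strict smooth base change. These isomorphisms are built at each level, modulo each power of $p$, for quasi-coherent complexes, so they need no coherence hypothesis. The direct image by a projection is, up to shift, the relative logarithmic de Rham cohomology.
\item Proper direct images preserve coherence. Without logarithmic poles, overcoherence is stable under inverse images, proper direct images, localizations and local cohomology.
\item If $g^\sharp$ is strict, then $g^\sharp_+\rho^*\simeq\rho^*g_+$. If it is a strict closed immersion, then $g_+^\sharp g^{\sharp!}\simeq\RG_Y$, and the Berthelot--Kashiwara equivalence holds for coherent complexes.
\item The functor $\rho^*$ has the left adjoint $\rho_\natural:=\widehat\D^{(\bullet)}_\PP\widehat\otimes^{\mathbb L}_{\widehat\D^{(\bullet)}_{\PP^\sharp}}-$, and $\rho_+\CC=\rho_\natural(\CC\otimes\O(\ZZ))$. One has $\rho_+\O=\O(\hdag Z)$, hence $\rho_+\rho^*\G=\G(\hdag Z)$. The same holds when only some components of $\ZZ$ are forgotten.
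\item If $\CC\in\Dd(\PP^\sharp)$ is localized along $Z$, then $\CC\simeq\rho^*\rho_+\CC$. Indeed $\widehat\D^{(\bullet)}_{\PP^\sharp}(Z)\to\widehat\D^{(\bullet)}_{\PP}(Z)$ is a lim-ind-isogeny: the level $m$ operator $x^k\partial^{\langle k\rangle}$ becomes divisible at level $m+1$ by a power of $p$ growing linearly with $k$, and this absorbs $x^{-k}$ at a higher level.
\end{enumerate}
\end{vide}

\begin{vide}[Banach systems]\label{banach}
Let $\PP$ be affine. A \emph{Banach system} is an inductive system $(C_m)$ of $K$-Banach spaces with compatible bounded actions of the rings $\Gamma(\PP,\widehat\D^{(m)}_{\PP^\sharp})$. Choosing stable lattices and sheafifying modulo the powers of $p$ gives an object of $\Dd(\PP^\sharp)$, functorially, and independently of the lattices. The same applies to bounded complexes of Banach systems.

Suppose that for each $m$ some transition map $C_m\to C_{m'}$ of such a complex is null-homotopic through bounded $K$-linear maps. Then the associated object is zero, because the transition map is killed by a power of $p$ on the cohomology of the lattices.

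On $\A^{n\sharp}$ we use the systems
\begin{equation}\label{series}
C_m=\Bigl\{\sum_{w\in\Omega}a_wx^w\ :\ |a_w|\,p^{|w^-|/p^m}\to0\Bigr\},\qquad |w^-|=\sum_i\max(0,-w_i).
\end{equation}
Here $\Omega$ is a product of sets $\alpha+\Z$ and $\alpha+\Z_{<0}$ with $\alpha\in\Z_{(p)}$. The operator $\theta_i=x_i\partial_i$ multiplies $x^w$ by $w_i$, and monomials leaving $\Omega$ are zero. In one variable these two sets give $\O(\hdag)x^\alpha$ and $\delta\,x^\alpha$, where $\O(\hdag)$ is the localization of $\O$ along the origin and $\delta=\O(\hdag)/\O$.
\end{vide}

\subsection{Forgetting the logarithmic structure along a smooth divisor}

From now on the divisor $\ZZ$ of $\PP$ is smooth, and $i\colon\ZZ\hookrightarrow\PP$ is the inclusion. In this subsection it has a global equation $t$.

\begin{vide}[Twists]
For $\alpha\in\Z_{(p)}$, let $\O t^\alpha$ be the free $\O_\PP$-module of rank one with $\nabla t^\alpha=\alpha t^\alpha dt/t$. It is a logarithmic module of every level, because $\binom\alpha k\in\Z_p$. The twist $\CC t^\alpha:=\CC\otimes\O t^\alpha$ is an exact autoequivalence preserving coherence. Multiplication by $t$ is a morphism $\CC t^{\alpha+1}\to\CC t^\alpha$.

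Put $\delta:=\RG_Z(\O)[1]$. If $\CC$ is supported on $Z$, then $\CC\otimes\delta=\CC[1]$.
\end{vide}

\begin{lemm}\label{rho}
Let $\G\in\Dd(\PP)$ be supported on $Z$.
\begin{enumerate}
\item For $\gamma\in\Z_{(p)}\setminus\N$ we have $\rho_\natural(\rho^*\G\,t^\gamma)=0$.
\item The counit fits locally in a distinguished triangle $\G[1]\to\rho_\natural\rho^*\G\to\G\to$.
\end{enumerate}
\end{lemm}

\begin{proof}
By the projection formula, $\rho_\natural(\rho^*\G\,t^\gamma)=\G\otimes\rho_\natural(\O t^\gamma)$. Near $Z$ the map $t$ is smooth, so the last factor is the inverse image of the coherent module $\D^\dag/\D^\dag(\theta-\gamma)$ on $\A^1$. For $\gamma\in\Z_{(p)}\setminus\N$ this module is $\O(\hdag)t^\gamma$ \cite[\S\S4--5]{Be0}, whence 1. For $\gamma=0$ it is an extension of $\O$ by $\D^\dag\partial/\D^\dag t\partial\simeq\delta$, whence 2.
\end{proof}

\begin{vide}[Bounded radius]\label{radius}
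Let $e\in\N$ and $q=p^{e+1}$. On $\A^1$, let $\delta_e$ be the level $e$ term $\widehat{\mathcal B}^{(e)}(0)/\O$ of $\delta$. After inverting $p$, it consists of the series $\sum_{k>0}b_kt^{-k}$ with $|b_k|p^{k/q}\to0$. It is a logarithmic module of \emph{every} level, so we may regard it as a constant system. There are compatible morphisms $\delta_e\to\delta_{e+1}\to\delta$ in $\Dd(\A^{1\sharp})$.

Choose a strictly decreasing sequence $(r_m)$ in $(p^{-1/q},1)\cap p^\Q$. Let $\cA_e$ be the Banach system of functions on the discs $|t|\le r_m$. Multiplication gives a morphism $\cA_e\otimes\delta_e\to\delta_e$, which is left inverse to $\delta_e\to\cA_e\otimes\delta_e$.

The system $\cA_e$ is supported at the origin. Indeed, for large $m$ we have $t^{p^{m+1}}=py$ with $y$ topologically nilpotent on the $m$-th disc. The relation $t^{p^{m+1}}X-p$ defining $\widehat{\mathcal B}^{(m)}(0)$ thus becomes $p$ times a unit.

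We also write $\delta_e$ and $\cA_e$ for the inverse images of these objects by $t\colon\PP^\sharp\to\A^{1\sharp}$.
\end{vide}

\begin{lemm}\label{disc}
If $\gamma\in\Z_{(p)}$ is not a negative integer, then $\rho_\natural(\cA_e\otimes\rho^*\G\,t^\gamma)=0$ for every $\G\in\Dd(\PP)$.
\end{lemm}

\begin{proof}
By the projection formula and base change, we may take $\G=\O$ and $\PP=\A^1$. The complex $\rho_\natural(\cA_et^\gamma)=\rho_+(\cA_et^{\gamma+1})$ is supported at the origin. By \ref{ops}(c) it vanishes if its direct image to $\mathrm{Spf}\,\V$ does.

By transitivity, this direct image is the cone of $\theta+\gamma+1$ on $\cA_e$. The operator multiplies $t^k$, for $k\ge0$, by the nonzero rational number $k+\gamma+1$, and $|k+\gamma+1|^{-1}=O(k)$. As $r_{m+1}<r_m$, its inverse is bounded from level $m$ to level $m+1$. We conclude by \ref{banach}.
\end{proof}

\section{Polar complexes, specializability}

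\subsection{Polar complexes}

\begin{defi}
An \emph{elementary complex of exponent} $\alpha\in\Z_{(p)}$ is a complex $\rho^*\G\,t^\alpha$ with $\G\in\Dd(\PP)$. It is \emph{polar} if $\G$ is coherent and supported on $Z$. These notions do not depend on $t$, since replacing $t$ by $ut$ tensors $\G$ with the rank one isocrystal $\O u^\alpha$.

For $c\in\R$ we define two thick subcategories $\Pol_c\subset\Ll_c$ of $\Dd(\PP^\sharp)$.
\begin{itemize}
\item A complex is in $\Ll_c$ if it lies locally in the thick subcategory generated by the elementary complexes of exponents $\alpha\ge c$.
\item A complex is in $\Pol_c$, or is \emph{$c$-polar}, if it lies locally in the thick subcategory generated by the elementary polar complexes of exponents $\alpha\in[c,c+1)$.
\end{itemize}
\end{defi}

\begin{vide}\label{kert}
Let $\G$ be a coherent $\Ddag$-module supported on $Z$. By the Berthelot--Kashiwara theorem for inductive systems \cite[5.3.7]{Ca4}, there is an exact sequence of modules
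\[
0\to i^!\G\to\rho^*\G\,t^{\alpha}\overset{t}{\longrightarrow}\rho^*\G\,t^{\alpha-1}\to0 .
\]
On the kernel, $t$ acts by $0$ and $\theta$ by $\alpha-1$. This kernel is a coherent logarithmic module, because $\widehat\D^{(m)}_{\ZZ,\Q}$ is locally the quotient of $\widehat\D^{(m)}_{\PP^\sharp,\Q}$ by $t$ and $\theta-\alpha+1$ for every $m$.
\end{vide}

\begin{lemm}\label{polarcoh}
Let $\QQ\in\Pol_c$ and $n\in\Z$.
\begin{enumerate}
\item Locally, $\H^n\QQ$ has a finite filtration whose quotients are elementary polar modules of exponents in $[c,c+1)$.
\item Every morphism from $\H^n\QQ$ to a coherent logarithmic module $\NN$ is zero.
\end{enumerate}
\end{lemm}

\begin{proof}
1) Let $\G,\G'$ be coherent modules supported on $Z$, and let $|\alpha-\alpha'|_\infty<1$. By adjunction and \ref{rho}, the group $\Hom(\rho^*\G\,t^\alpha,\rho^*\G't^{\alpha'})$ is zero if $\alpha\ne\alpha'$, and is $\Hom(\G,\G')$ if $\alpha=\alpha'$. Hence the elementary polar modules of exponents in $[c,c+1)$ are stable under kernels and cokernels. So are their finite extensions, by the snake lemma and induction on the lengths of the two filtrations. The complexes whose cohomology modules are such extensions therefore form a thick subcategory.

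2) By 1) we may take $\PP$ affine and the source equal to $\rho^*\G\,t^\alpha$. The morphism is represented by $\O$-linear maps $\phi\colon G^{(m)}\to N^{(m')}$. Here $G^{(m)}$ is the direct image at finite level of a coherent module $G_Z^{(m)}$ on $\ZZ$, and $N^{(m')}$ is a finite module over a noetherian ring of logarithmic operators.

The subspace $\bigoplus_k\partial_t^kG^{(m)}_{Z,\Q}$ is dense in $G_\Q^{(m)}$. It is $t$-divisible, and each of its elements is killed by a power of $t$. In $N^{(m')}_\Q$ the kernels of the powers of $t$ are submodules, so they stabilize, say at $\ker t^\nu$. An element of the dense subspace can be written $t^\nu y$ with $y$ in that subspace, and $\phi(t^\nu y)=t^\nu\phi(y)=0$. By continuity $\phi_\Q=0$. The $p$-torsion of $N^{(m')}$ is bounded, so the morphism is zero.
\end{proof}

Although polarity is defined locally, it can be made global. We use the standard nilpotence argument for Adams towers.

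\begin{prop}\label{global}
If $\ZZ$ has a global equation, then $\Pol_c$ is the thick subcategory generated by the elementary polar complexes on $\PP$ of exponents in $[c,c+1)$.
\end{prop}

\begin{proof}
1) Let $\QQ\in\Pol_c$. Choose an open covering $\U_1,\dots,\U_n$ and a finite set $\Sigma\subset[c,c+1)$ such that $\QQ|\U_j$ lies in the thick subcategory $\mathsf T_j$ generated by the elementary polar complexes on $\U_j$ of exponents in $\Sigma$. Put $\QQ_0=\QQ$ and complete the units of adjunction to triangles
\[
\QQ_{k+1}\to\QQ_k\to\bigoplus_{\alpha\in\Sigma}\rho^*\rho_\natural(\QQ_kt^{-\alpha})\,t^\alpha\to .
\]
By \ref{rho} and induction on $k$, the complexes $\rho_\natural(\QQ_kt^{-\alpha})$ are coherent and supported on $Z$, and $\QQ_k|\U_j\in\mathsf T_j$. The third terms are thus sums of elementary polar complexes on $\PP$.

2) Consider the complexes $\CC$ on $\U_j$ such that every morphism from any $\QQ_k|\U_j$ to a shift of $\CC$ vanishes on some $\QQ_{k'}|\U_j$. They form a thick subcategory. By adjunction it contains the generators of $\mathsf T_j$, with $k'=k+1$. It therefore contains $\QQ_k|\U_j$. So for each $k$ there is $k'$ such that $\QQ_{k'}\to\QQ_k$ is zero on every $\U_j$.

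3) By Mayer--Vietoris, a composite of $n$ morphisms of complexes of sheaves, each zero on every $\U_j$, is zero. Applying this to representatives, we find that $\QQ_k\to\QQ$ is zero for large $k$. Then $\QQ$ is a direct summand of the cone of this morphism, which is an iterated extension of the third terms above.
\end{proof}

\subsection{Orthogonality and its consequences}

\begin{theo}\label{orth}
Let $\NN\in\Ll_c$ be coherent. Then $\Hom(\NN,\QQ)=0$ for every $c'\le c$ and every $\QQ\in\Pol_{c'}$.
\end{theo}

\begin{proof}
0) By \eqref{homlim}, it suffices to prove that $\R\mathcal Hom(\varinjlim\NN,\varinjlim\QQ)=0$, which is a local statement. So we may assume that $\ZZ$ has a global equation and that $\QQ=\rho^*\G\,t^\beta$, with $\G$ supported on $Z$ and $\beta<c+1$. Let $\phi\colon\NN\to\QQ$ be a morphism. Write $\QQ=\CC\otimes\delta$ with $\CC=\QQ[-1]$.

1) \emph{The morphism $\phi$ factors through $\CC\otimes\delta_e$ for some $e$.} The diagonal is cofinal among the pairs $(e,m)$. Hence the cohomology sheaves of $\varinjlim(\CC\otimes\delta)$ are the inductive limits over $e$ of those of $\varinjlim(\CC\otimes\delta_e)$. These complexes are uniformly bounded. Since $\varinjlim\NN$ is coherent and $P$ is noetherian, $\Hom(\varinjlim\NN,-)$ commutes with such limits. The claim follows from \eqref{homlim}.

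2) \emph{The morphism $\phi$ factors through $\cA_e\otimes\NN$.} By \ref{radius}, it equals the composite
\[
\NN\to\cA_e\otimes\NN\to\cA_e\otimes\CC\otimes\delta_e\to\CC\otimes\delta_e\to\QQ .
\]

3) By adjunction, $\Hom(\cA_e\otimes\NN,\QQ)=\Hom(\rho_\natural(\cA_e\otimes\NN t^{-\beta}),\G)$. The complex $\NN t^{-\beta}$ is locally built from elementary complexes of exponents at least $c-\beta>-1$. So $\rho_\natural(\cA_e\otimes\NN t^{-\beta})=0$ by \ref{disc}, and $\phi=0$.
\end{proof}

\begin{defi}
A complex $\CC\in\Ll_c$ is \emph{$c$-specializable} if there is a distinguished triangle
\begin{equation}\label{triangle}
V^c\CC\to\CC\to Q^c\CC\to
\end{equation}
with $V^c\CC$ coherent and $Q^c\CC\in\Pol_c$. A complex $\M\in\Dd(\PP)$ is \emph{specializable} if $\rho^*\M$ is $0$-specializable. We then write $V^c\M$ and $Q^c\M$, omitting $\rho^*$.
\end{defi}

\begin{prop}\label{formal}
\begin{enumerate}
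\item The triangle \eqref{triangle} is unique up to unique isomorphism, and functorial.
\item The $c$-specializable complexes form a thick subcategory, on which $V^c$ and $Q^c$ are triangulated functors.
\item Being $c$-specializable is a local property.
\item A $c$-specializable complex is $c'$-specializable for every $c'\le c$.
\item Let $g^\sharp\colon\PP'^\sharp\to\PP^\sharp$ be proper and strict, with $\ZZ'$ smooth. If $\M'\in\Dd(\PP')$ is specializable, so is $g_+\M'$, and $V^cg_+\M'=g^\sharp_+V^c\M'$ for $c\le0$.
\end{enumerate}
\end{prop}

\begin{proof}
1) We have $V^c\CC\in\Ll_c$. By \ref{orth}, there is no nonzero morphism from $V^c\CC$ to a shift of $Q^c\CC'$. So a morphism $\CC\to\CC'$ extends uniquely to the triangles.

2) Stability under cones follows from 1) and the octahedral axiom. An idempotent of $\CC$ lifts uniquely to an idempotent of $V^c\CC$, which splits. Then $V^c\CC\to\CC$ is a direct sum of two morphisms with coherent sources, whose cones are summands of $Q^c\CC$.

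3) It is enough to treat a covering by two open sets. By 1), the two coherent complexes are isomorphic over $\CC$ on the intersection. Mayer--Vietoris glues them to some $\NN\in D^{\rm b}_{\rm coh}(\Dlog)$, with a morphism $\NN\to\varinjlim\CC$ extending the given ones. By \eqref{homlim} this comes from a morphism $\NN\to\CC$ which still extends them. Its cone is locally $c$-polar, hence $c$-polar.

4) The complex $V^c\CC$ is coherent, so it is $c'$-specializable. By 2) and 3), it remains to treat an elementary polar module $\rho^*\G\,t^\alpha$ with $\alpha\ge c'$. Take $n=\lfloor\alpha-c'\rfloor$. By \ref{kert}, the morphism $t^n\colon\rho^*\G\,t^\alpha\to\rho^*\G\,t^{\alpha-n}$ is onto, with coherent kernel and $c'$-polar target.

5) By 3), we may assume that $\ZZ$ has a global equation $t$. Then $g^\sharp_+(\rho^*\G\,t^\alpha)=\rho^*(g_+\G)\,t^\alpha$, so $g_+^\sharp$ preserves $\Pol_c$ by \ref{global}. It also preserves coherence and commutes with $\rho^*$.
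\end{proof}

\subsection{The filtration of a specializable module}

\begin{prop}\label{texact}
Let $\M\in\Dd(\PP)$ be coherent and specializable, and let $c\le0$. Then each $\H^n\M$ is specializable, and $V^c\H^n\M=\H^nV^c\M$. If $\M$ is a module, then $V^c\M$ is its unique coherent logarithmic submodule with $c$-polar quotient.
\end{prop}

\begin{proof}
The connecting morphisms $\H^nQ^c\M\to\H^{n+1}V^c\M$ vanish by \ref{polarcoh}.2. We obtain exact sequences $0\to\H^nV^c\M\to\rho^*\H^n\M\to\H^nQ^c\M\to0$, whose last terms are $c$-polar by \ref{polarcoh}.1. Uniqueness is \ref{formal}.1.
\end{proof}

\begin{theo}\label{filtration}
Let $\M$ be a specializable coherent $\Ddag$-module. For $-1<c\le0$ and $n\in\N$, put $V^{c+n}\M:=t^nV^c\M$. Put $\gr^\alpha_V:=V^\alpha/V^{>\alpha}$.
\begin{enumerate}
\item The $V^c\M$, $c\in\R$, form a decreasing filtration by coherent $\Dlog$-submodules, exact in $\M$. Its jumps lie in finitely many classes of $\Z_{(p)}/\Z$.
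\item We have $tV^c\subset V^{c+1}$, with equality for $c>-1$, and $\partial_tV^c\subset V^{c-1}$.
\item Once $t$ is chosen, $\gr_V^\alpha\M$ is a coherent $\D^\dag_{\ZZ,\Q}$-module on which $\theta-\alpha$ is nilpotent.
\item We have $\rho_+V^0\M\simeq\M(\hdag Z)$ and $\Ddag\cdot V^{-1}\M=\M$. For $c>-1$ we have $V^c\M\riso V^c(\M(\hdag Z))$.
\item We have $i^!\M\simeq[\gr_V^{-1}\M\overset{t}{\to}\gr_V^0\M]$, in degrees $0$ and $1$.
\end{enumerate}
\end{theo}

\begin{proof}
1) \emph{Nonpositive indices.} Exactness follows from \ref{formal}.2 and \ref{texact}. On a finite covering, filter $Q^0\M$ as in \ref{polarcoh}.1. Let $\Sigma$ be the union of $\Z$ and of the classes modulo $\Z$ of the exponents which occur.

For $c\le0$ we have $V^c\M/V^0\M=V^c(Q^0\M)$. The proof of \ref{formal}.4 computes $V^c$ on each elementary piece. Consequently, for $c'\le c\le0$, the quotient $V^{c'}\M/V^c\M$ is locally a finite extension of coherent $\D^\dag_{\ZZ,\Q}$-modules on which $\theta$ is a scalar in $\Sigma\cap[c',c)$.

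So the negative jumps lie in $\Sigma$, and $\theta-\alpha$ is nilpotent on $\gr^\alpha_V\M$ for $\alpha<0$. The relation $\theta t=t(\theta+1)$ then forces $t$ to act by zero on $\gr_V^\alpha\M$.

2) \emph{For $c\le0$, the map $t\colon\M/V^{c-1}\M\to\M/V^c\M$ is bijective.} Consider the cone of $t\colon\rho^*\M\,t\to\rho^*\M$. It lies in $\Ll_0$. It is coherent, since this holds for the corresponding cones of $V^0\M$ and, by \ref{kert}, of $Q^0\M$. Hence $Q^c$ kills it. As $Q^c(\rho^*\M\,t)=(Q^{c-1}\M)t$, the claim follows.

In particular $V^{c-1}\M=\{u:tu\in V^c\M\}$ for $c\le0$. This gives $tV^{c-1}\subset V^c$ and, since $t\partial_t$ preserves $V^c$, also $\partial_tV^c\subset V^{c-1}$.

3) \emph{Localization.} By \ref{rho}, the functor $\rho_\natural$ kills $\Pol_{-1}$, so $\rho_+$ kills $\Pol_0$. Therefore $\rho_\natural V^{-1}\M=\rho_\natural\rho^*\M$, whose $\H^0$ maps onto $\M$. Also $\M':=\M(\hdag Z)=\rho_+\rho^*\M=\rho_+V^0\M$ is coherent.

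It follows that $\rho^*\RG_Z\M$ is $c$-polar for $-1<c\le0$. Hence $\M'$ is specializable, and $V^c\M=V^c\M'$ in this range. As $t$ is bijective on $\M'$, the equality extends to all $c>-1$.

4) \emph{Positive indices.} By 2), we have $tV^c\M'=V^{c+1}\M'$ for every $c\in\R$. The remaining parts of assertions 1 and 3 thus follow from step 1) applied to $\M'$. For $c>0$ we have $\partial_tV^c=(\theta+1)V^{c-1}\subset V^{c-1}$.

5) The complex $i^!\M$ is $[\M\overset{t}{\to}\M]$. The map $t$ is bijective from $\M/V^{-1}$ to $\M/V^0$, and from $V^{>-1}$ to $V^{>0}$. This proves the last assertion.
\end{proof}

\begin{rema}\label{nonunique}
The polar condition cannot be dropped. On $\A^1$, the Dirac module $\delta$ is also $\D^\dag/\D^\dag(t-p)$. Let $u$ be the class of $1$ and put $e_k=p^k\partial^{[k]}u$. The logarithmic submodule $\NN$ generated by $u$ consists of the series $\sum c_ke_k$ with exponentially decreasing coefficients. It is coherent, with the single relation $t-p$.

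Since $te_k=p(e_k-e_{k-1})$, the action of $t$ on $\NN$ is bijective. The constant filtration $\NN$ therefore generates $\delta$ and satisfies \ref{filtration}.2--3, with all graded pieces zero. But $\gr_V^{-1}\delta=K$. The filtration has been fooled by a singularity at $t=p$, inside the tube of the origin.
\end{rema}

\section{Logarithmic direct images by a monomial}

\subsection{The constant coefficient}

Let $a\in\N^r$, and let $\gamma^\sharp\colon\A^{r\sharp}\to\A^r\times\A^{1\sharp}$ be the graph of $t=x^a$. The target has logarithmic poles only along $t=0$. For a nonempty subset $I\subset\{1,\dots,r\}$ with complement $J$, let $\CC_I=\delta_I\boxtimes\O_J(\hdag)$ be the system \eqref{series} with $\Omega=\Z_{<0}^I\times\Z^J$. The local cohomology of $\O$ along the coordinate divisor is an iterated extension of shifts of the $\CC_I$.

\begin{prop}\label{monomial}
The complex $\gamma^\sharp_+\CC_I$ is a finite direct sum of shifts of modules
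\[
\rho^*\bigl(\delta_I\boxtimes\O_J(\hdag)x_J^{-ba_J}\boxtimes\delta\bigr)\,t^b,\qquad b\in\Z_{(p)}\cap[0,1),\quad ba_I\in\Z^I .
\]
\end{prop}

\begin{proof}
1) \emph{Reduction to a toric morphism.} The complex $\gamma_+^\sharp\CC_I$ is supported on $x_I=0$. By \ref{ops}(c) it is the direct image, by the strict immersion of $\{x_I=0\}$, of its own projection to $\A^J\times\A^{1\sharp}$.

Let $g^\sharp\colon\A^{r\sharp}\to\A^{J\sharp}\times\A^{1\sharp}$ be $x\mapsto(x_J,x^a)$. By \ref{ops}(c) and (d), it suffices to show that $g^\sharp_+\CC_I$ is a finite sum of shifts of modules $\O_J(\hdag)x_J^{-ba_J}\boxtimes\delta\,t^b$, with $b$ as stated.

2) \emph{A Koszul complex.} Write $s=t\partial_t$. Let $R_m$ be the Banach algebra with orthonormal basis the level $m$ operators $t^k\partial_t^{\langle k\rangle}=\lfloor k/p^m\rfloor!\binom sk$. We have $\|s\|\le1$. By Vandermonde's identity, the translations $s\mapsto s+\beta$ with $\beta\in\Z_p$ are isometries. The formula $\binom sk=\frac sk\binom{s-1}{k-1}$ shows that $\varphi\mapsto(\varphi-\varphi(0))/s$ has norm at most $p^m$. Therefore the sequences
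\begin{equation}\label{eval}
0\to R_m\xrightarrow{\ s-\beta\ }R_m\xrightarrow{\ \varphi\mapsto\varphi(\beta)\ }K\to0
\end{equation}
are split exact, with splittings bounded uniformly in $\beta\in\Z_p$.

Factor $g^\sharp$ as the graph into $\A^{r\sharp}\times\A^{1\sharp}$, followed by the projection. The logarithmic operators of level $m$ on this product have a topological $\O$-basis formed by the products of the level $m$ binomials in $s$ and in the $\theta_j+a_js$; this is a monomial change of coordinates on the torus. The fields $\theta_j+a_js$ are the images of the $\theta_j$ under the graph. So the direct image of $\CC_I$ by the graph is the Banach system $R_\bullet\widehat\otimes\,\CC_I$. The operator $s$ acts on the first factor, $x_j\partial_j$ acts by $\theta_j-a_js$, and
\[
t\cdot(\varphi(s)\otimes v)=\varphi(s-1)\otimes x^av .
\]
Up to shift, $g_+^\sharp\CC_I$ is the Koszul complex of the operators $\theta_i-a_is$, $i\in I$, on this system. It is the completed sum, over $w\in\Z_{<0}^I$, of the complexes
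\[
K_w=\mathrm{Kos}\bigl(R_\bullet;(w_i-a_is)_{i\in I}\bigr)\,\widehat\otimes\,x_I^w\O_J(\hdag).
\]
Among the coordinates and vector fields of the target, only $t$ changes $w$, and it adds $a_I$. So the complex is the direct sum of two complexes of logarithmic modules, according to whether or not $w\in\Z_pa_I$.

3) \emph{The part with $w\notin\Z_pa_I$ vanishes.} Suppose first that $w\notin\Q a_I$. In a fixed basis of the lattice $\{\lambda\in\Z^I:\lambda\cdot a_I=0\}$, choose $\lambda$ with $\lambda\cdot w\ne0$. Then $\sum\lambda_i(w_i-a_is)$ is the nonzero integer $\lambda\cdot w$. Hence $K_w$ has a contracting homotopy of norm at most $|\lambda\cdot w|^{-1}=O(|w^-|)$.

Suppose next that $w=\beta a_I$ with $\beta\in\Q\setminus\Z_p$. Then $|\beta|>1\ge\|s\|$, so $\beta-s$ has an inverse of norm less than $1$. Hence $K_w$ has a contracting homotopy of norm bounded independently of $w$. This is the case created by multiplicities divisible by $p$.

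Polynomial growth in $|w^-|$ is absorbed by passing from level $m$ to level $m+1$ in \eqref{series}. So this part is zero by \ref{banach}.

4) \emph{The part with $w\in\Z_pa_I$.} It is empty if $a_i=0$ for some $i\in I$. Otherwise $w=\beta a_I$, where $\beta$ runs over the negative elements of $\frac1d\Z$ and $d$ is the prime-to-$p$ part of $\gcd(a_I)$. The operators of the Koszul complex are the multiples $a_i(\beta-s)$ of a single operator. By \eqref{eval}, this part is a finite sum of shifts of
\[
S=\widehat{\bigoplus_{\beta}}\ x_I^{\beta a_I}\O_J(\hdag).
\]
On the summand of index $\beta$, the operator $s$ acts by $\beta$, the operator $x_j\partial_j$ by $\theta_j-a_j\beta$, and $t$ by multiplication by $x^a$. Thus the map
\[
x_I^{\beta a_I}x_J^{e}\longmapsto x_J^{e-\beta a_J}\,t^\beta\qquad(e\in\Z^J)
\]
commutes with all the operators.

Each of the two sizes $-\beta\sum_{i\in I}a_i+|e^-|$ and $-\beta+|(e-\beta a_J)^-|$ is bounded by a constant multiple of the other. So this map and its inverse are bounded after raising the level by a constant. We obtain $S\simeq\bigoplus_b\O_J(\hdag)x_J^{-ba_J}\boxtimes\delta\,t^b$, where $b$ runs over $\frac1d\Z\cap[0,1)$.
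\end{proof}

\subsection{D\'evissage of log-isocrystals}

\begin{vide}\label{logisoc}
A \emph{log-isocrystal} on a pair $\Y^\sharp=(\Y,\T)$ is a coherent $\D^\dag_{\Y^\sharp,\Q}$-module which is locally projective of finite type over $\O_{\Y,\Q}$ \cite{Ca1}. These are the realizations of the locally free convergent log-isocrystals on $(Y,T)$ \cite[\S6.4]{Ke1}. On an affine, the corresponding object of $\Dd(\Y^\sharp)$ is the constant Banach system of global sections.

We use two results on log-isocrystals $\E$ with nilpotent residues. They are stable under kernels and cokernels \cite[\S3.2]{Ke1}. Moreover $\E(\hdag T)$ is an overholonomic $\D^\dag_{\Y,\Q}$-module, in particular an overcoherent one; this needs no Frobenius structure \cite[\S\S2.2--2.3]{CT}.
\end{vide}

\begin{prop}\label{devlog}
A log-isocrystal $\E$ with nilpotent residues lies locally in the triangulated subcategory generated by the complexes $\rho^*\G$, where $\G\in\Dd(\Y)$ is overcoherent.
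\end{prop}

\begin{proof}
We argue by induction on $\dim Y$, with $\Y$ affine and equipped with coordinates adapted to $\T$. The assertion holds for $\E(\hdag T)$ by \ref{logisoc}, \ref{ops}(e) and \ref{LD}. The complex $\RG_T\E$ is an iterated extension of localizations of the $\RG_{T_j}\E$, where the $\T_j$ are the components of $\T$. It is thus enough to treat $\RG_{T_1}\E$, where $\T_1=V(x)$.

1) \emph{The structure of $\E$ on the tube of $T_1$.} This is Christol's transfer theorem in the relative form of \cite[\S3.6]{Ke1}; we recall the argument. Put $\theta=x\partial_x$, $E=\Gamma(\Y,\E)$ and $E_0=E/xE$. Let $N$ be the residue on $E_0$, with $N^\nu=0$. The coordinates identify the tube with the product of $\T_{1,K}$ and an open unit disc.

Let $\Pi_k\in\Q[\theta]$ be the product of $\binom{\theta-1}{k}^\nu$ by its inverse modulo $\theta^\nu$, taken of degree less than $\nu$. On $E/x^{k+1}E$ it is the projector onto the generalized kernel of $\theta$. Hence $(\Pi_k-\Pi_{k-1})E\subset x^kE$. As $E$ is a Banach module at every level, the norms of the $\Pi_k$ on $E$ grow subexponentially. So the $\Pi_k$ converge on the tube.

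The limit lifts each element of $E_0$ to a section killed by $\theta^\nu$. Such a lift is unique, as one sees modulo the powers of $x$. The lifting is therefore $\O_{\T_1}$-linear and commutes with the other derivations. Apply the same construction to the dual of $\E$. The pairing of two lifts is killed by a power of $\theta$, so it does not depend on $x$. It follows that, on the tube, $\E$ is the inverse image of $E_0$, with $\theta$ acting by $x\partial_x+N$.

2) We have $\RG_{T_1}\E[1]=\delta\otimes\E$. Each term of the Banach system $\delta$ is a module over the functions on a closed tube of radius less than $1$. By 1), the system $\delta\otimes\E$ is therefore $\delta\boxtimes E_0$, with $\theta$ acting by $\theta\otimes1+1\otimes N$.

Filter $E_0$ by the kernels of the powers of $N$. By \ref{logisoc}, the quotients $\E_1$ are log-isocrystals with nilpotent residues on $\T_1$. Each $\delta\boxtimes\E_1$ is obtained by restriction of scalars from the direct image of $\E_1$ by the strict immersion of $\T_1$ in $(\Y,\bigcup_{j\ne1}\T_j)$. The induction hypothesis and \ref{ops}(b), (c) complete the proof.
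\end{proof}

\subsection{Direct images of log-isocrystals}

\begin{prop}\label{model}
Let $g^\sharp\colon\Y^\sharp\to\PP^\sharp$ be a morphism of pairs such that $g$ is a closed immersion. Assume that near each point of $Y$ there are functions $x_1,\dots,x_r$ on $\PP$, an equation $t$ of $\ZZ$, and $a\in\N^r$, such that:
\begin{itemize}
\item the morphism $q=(x_1,\dots,x_r,t)\colon\PP\to\A^r\times\A^1$ is smooth;
\item the $x_j$ restrict to equations of the components of $\T$, and $t=x^a$ on $\Y$.
\end{itemize}
Let $\E$ be a log-isocrystal with nilpotent residues on $\Y^\sharp$. Then $\M=g_+\E(\hdag T)$ is specializable, and $V^0\M=g_+^\sharp\E$.
\end{prop}

\begin{proof}
Consider the triangle $g^\sharp_+\E\to g^\sharp_+\E(\hdag T)\to g^\sharp_+\RG_T\E[1]\to$. Its first term is coherent.

1) \emph{The second term is $\rho^*\M$.} It is localized along $Z$, because $g^{-1}(Z)\subset T$. By \ref{ops}(d), its image by $\rho_+$ is $g_+\rho_+\E(\hdag T)=\M$. We conclude by \ref{ops}(e).

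2) \emph{The third term is $0$-polar.} This is a local assertion, so we may use $q$. Let $\gamma'^\sharp\colon\Y'^\sharp\to\PP^\sharp$ be the base change of $\gamma^\sharp$ by $q$. Thus $\Y'=V(t-x^a)$, with divisor $\T'=V(x_1\cdots x_r)$. The morphism $g^\sharp$ factors through a strict closed immersion $\Y^\sharp\to\Y'^\sharp$. By \ref{devlog} and \ref{ops}(c), it suffices to treat $\gamma'^\sharp_+\RG_{T'}\rho^*\G$, with $\G$ overcoherent on $\Y'$.

Put $\G'=\gamma'_+\G[-1]$. It is overcoherent on $\PP$, and $\gamma'^*\G'=\G$. The projection formula and base change give
\[
\gamma'^\sharp_+\RG_{T'}\rho^*\G\simeq\rho^*\G'\otimes q^{\sharp*}\gamma^\sharp_+\RG_{V(x_1\cdots x_r)}\O .
\]
By \ref{monomial}, this is an iterated extension of shifts of complexes $\rho^*\G''\,t^b$ with $b\in\Z_{(p)}\cap[0,1)$, where
\[
\G''=\RG_{V(t,x_I)}(\G')\otimes q^*\bigl(\O_J(\hdag)x_J^{-ba_J}\bigr).
\]
The complex $\G''$ is supported on $Z$, and it remains to see that it is coherent. Choose $n$ prime to $p$ with $nb\in\Z$. Let $\kappa$ be the finite covering of $\PP$ which extracts $n$-th roots of the $x_j$, $j\in J$. Its source is smooth because $q$ is. By the projection formula, $\G''$ is a direct summand of the image by $\kappa_+\kappa^*$ of a localization of $\RG_{V(t,x_I)}\G'$. So it is overcoherent by \ref{ops}(b).
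\end{proof}

\begin{theo}\label{logimage}
Let $g^\sharp\colon\Y^\sharp\to\PP^\sharp$ be a projective morphism of pairs, with $\ZZ$ smooth. Let $\E$ be a log-isocrystal with nilpotent residues on $\Y^\sharp$. Then $\M=g_+\E(\hdag T)$ is specializable, and $\H^ng_+^\sharp\E\riso V^0\H^n\M$ for every $n$.
\end{theo}

\begin{proof}
By \ref{texact}, it suffices to show that $g_+^\sharp\E=V^0\M$, which is local on $\PP$. Away from $Z$ it follows from $\rho_+\RG_T\E=0$, a consequence of \ref{devlog} and \ref{ops}(d).

We may thus assume that $\PP$ is affine and that $t\colon\PP\to\A^1$ is smooth. Choose an immersion $\Y\to\widehat{\mathbb P}^N$. Then $\Y$ is closed in $\PP\times\widehat{\mathbb P}^N$. Locally on $\Y$ write $t=ux^a$, with $u$ a unit, and extend $u$ and the $x_j$ to functions on an open subset of $\widehat{\mathbb P}^N$. The functions $x_1,\dots,x_r,t/u$ on the product satisfy the hypotheses of \ref{model}. We conclude by applying \ref{formal}.5 to the projection.
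\end{proof}

\section{Overholonomic $F$-complexes}

\subsection{Existence of the filtration}

\begin{vide}\label{inputs}
We recall the d\'evissage used in \cite[\S2.3]{CT}; see \cite{Ca3} and \cite[\S1]{AC1} for the case of a nonproper ambient space. Let $\PP$ be quasi-projective, $X\subset P$ a closed subvariety, and $H$ a divisor of $P$ such that $X\setminus H$ is smooth and dense in $X$. An $F$-isocrystal $E$ on $X\setminus H$, overconvergent along $X\cap H$, defines an overholonomic $F$-module $\mathrm{sp}_+E$ on $\PP$. If $X$ is smooth, then $\mathrm{sp}_+E$ is locally the direct image of the realization of $E$ on any smooth lifting of $X$ inside $\PP$. We use the following three results.
\begin{enumerate}[(i)]
\item Let $\M$ be an overholonomic $F$-complex and $X$ an irreducible component of its support. There is a divisor $H$ not containing $X$ such that the cohomology modules of $\M(\hdag H)$ are of the form $\mathrm{sp}_+E$. One may enlarge $H$.
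\item There is a projective, generically \'etale alteration $f\colon Y\to X$ such that $Y$ is smooth, $T=f^{-1}(H)$ is a strict normal crossing divisor, and $f^*E$ extends to a convergent log-isocrystal with nilpotent residues on $(Y,T)$. This is Kedlaya's theorem \cite[2.4.4]{Ke4}, followed if necessary by a further alteration to make $Y$ quasi-projective.
\item Embed $Y$ in $\PP\times\widehat{\mathbb P}^N$ over $\PP$, and let $\pi$ be the projection. If $H'\supset H$ is a divisor such that $f$ is finite \'etale over $X\setminus H'$, then $(\mathrm{sp}_+E)(\hdag H')$ is a direct summand of $(\pi_+\mathrm{sp}_+f^*E)(\hdag H')$.
\end{enumerate}
\end{vide}

\begin{theo}\label{main}
Every overholonomic $F$-complex $\M$ on $\PP$ is specializable along every smooth divisor $\ZZ$.
\end{theo}

\begin{proof}
0) The assertion is local by \ref{formal}.3, and trivial away from $Z$. So assume that $\PP$ is affine and that $t\colon\PP\to\A^1$ is smooth. We use noetherian induction on the support of $\M$. If this support lies in $Z$, then $\rho^*\M$ is $0$-polar and we are done.

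Otherwise, let $X$ be a component of the support not contained in $Z$, and choose $H\supset Z$ as in \ref{inputs}(i). The complex $\RG_H\M$ has smaller support. By \ref{formal}.2 we may therefore assume that $\M=\mathrm{sp}_+E$.

1) Take $f\colon Y\to X$ as in \ref{inputs}(ii). Choose an immersion $Y\to\mathbb P^N_k$, and put $\M'=\mathrm{sp}_+f^*E$ on $\PP'=\PP\times\widehat{\mathbb P}^N$. \emph{We claim that $\M'$ is specializable along $\pi^{-1}(\ZZ)$.}

By \ref{formal}.3 it suffices to work near a point of $Y$, so no global lifting of $Y$ is needed. Let $\bar x_1,\dots,\bar x_r$ be equations of the components of $T$ through that point, and write $t=\bar u\bar x^a$ on $Y$, with $\bar u$ a unit. Lift $\bar u$ and the $\bar x_j$ to functions $u$ and $x_j$ on an open subset of $\widehat{\mathbb P}^N$. The morphism $(x_1,\dots,x_r,t/u)$ is smooth at the point. Hence $V(t/u-x^a)$ is a smooth formal scheme there, and its special fibre contains $Y$.

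Locally, $Y$ lifts to a smooth closed formal subscheme $\Y$ of $V(t/u-x^a)$, on which the $x_j$ define a relative strict normal crossing divisor. The module $\M'$ is the direct image of $\E(\hdag T)$, where $\E$ is the realization on this pair of the logarithmic extension of $f^*E$. The claim now follows from \ref{model}.

2) By \ref{formal}.5, the complex $\pi_+\M'$ is specializable. Choose $H'$ as in \ref{inputs}(iii), not containing $X$. The overholonomic $F$-complexes $\RG_{H'}\pi_+\M'$ and $\RG_{H'}\M$ have smaller support, so they are specializable. By \ref{formal}.2, so are successively $(\pi_+\M')(\hdag H')$, its direct summand $\M(\hdag H')$, and $\M$.
\end{proof}

Together with \ref{formal}.5, \ref{texact} and \ref{filtration}, this proves assertions 1, 2, 3 and 5 of the theorem of the introduction. For assertion 5, positive indices follow by twisting.

\subsection{Comparison with nearby cycles}

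In this subsection $\ZZ$ has a global equation $t$.

\begin{vide}
Let $\M$ be an overholonomic $F$-module localized along $Z$. Its extension by zero is $\M(!Z):=\mathbb D\bigl((\mathbb D\M)(\hdag Z)\bigr)$, where $\mathbb D$ is the duality functor. Put $\M_n=\M\otimes(\O[s]/s^n)t^s$. Up to a Tate twist, the unipotent nearby cycles of \cite[\S2]{AC2} are given by
\[
i_+\Psi^{\rm un}_t(\M)=\mathrm{coker}\bigl(\M_n(!Z)\to\M_n\bigr)\qquad(n\gg0).
\]
Since $\rho^*\M\simeq\rho^*\M\,t$, the quotient $\M/V^c\M$ is $c$-polar for every real $c$. By uniqueness, we get $V^c(\M t^{-\alpha})=(V^{c+\alpha}\M)t^{-\alpha}$ for $\alpha\in\Z_{(p)}$. Likewise $V^c\M_n=V^c\M\otimes(\O[s]/s^n)t^s$, because the second factor is an iterated extension of $\O$.
\end{vide}

\begin{theo}\label{nearby}
Let $\M$ be an overholonomic $F$-module localized along $Z$.
\begin{enumerate}
\item We have $\Ddag\otimes^{\mathbb L}_{\Dlog}V^{-1}\M\simeq\M$ and $\Ddag\otimes^{\mathbb L}_{\Dlog}V^0\M\simeq\M(!Z)$.
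\item For $\alpha\in\Z_{(p)}$ we have $\gr_V^\alpha\M\simeq\Psi_t^{\rm un}(\M t^{-\alpha})$, with $\theta-\alpha$ corresponding to $-s$.
\end{enumerate}
\end{theo}

\begin{proof}
1) We have $\rho_\natural V^{-1}\M=\rho_+V^0\M=\M$ by \ref{filtration}.4.

Both $\rho_\natural V^0\M$ and $\M(!Z)$ map to $\M$, with coherent cones supported on $Z$. Neither has a nonzero morphism to a coherent complex supported on $Z$. For the first this is \ref{orth} and adjunction. For the second it follows by duality, since a complex supported on $Z$ has no nonzero morphism to a localized one. These properties determine an object over $\M$ up to unique isomorphism.

2) Twisting reduces us to $\alpha=0$, at the cost of replacing Frobenius by a power. By 1) applied to $\M_n$, the cone of $\M_n(!Z)\to\M_n$ is $\rho_\natural(V^{-1}\M_n/V^0\M_n)$.

For $-1<\beta<0$, the functor $\rho_\natural$ kills $\gr^\beta_V\M_n$, by \ref{kert} and \ref{rho}. So the required cokernel is $\Ddag\otimes_{\Dlog}\gr_V^{-1}\M_n$. As $t$ kills $\gr_V^{-1}\M_n$ and $\theta+1=\partial_tt$, this is
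\[
i_+\bigl(\gr_V^{-1}\M_n/(\theta+1)\bigr)=i_+\bigl((\gr_V^{-1}\M)[s]/(s^n,\ \theta+1+s)\bigr).
\]
Since $\theta+1$ is nilpotent on $\gr_V^{-1}\M$, the right side is $i_+\gr_V^{-1}\M$ for large $n$. Finally, $t$ identifies $\gr_V^{-1}\M$ with $\gr_V^0\M$.
\end{proof}

\begin{coro}
For every overholonomic $F$-module $\M$, the modules $\gr_V^\alpha\M$ are overholonomic. For $\alpha>-1$ in $\Z_{(p)}$, we have $\gr_V^\alpha\M\simeq\Psi^{\rm un}_t(\M(\hdag Z)t^{-\alpha})$.
\end{coro}

\begin{proof}
For $\alpha>-1$, use \ref{filtration}.4, \ref{nearby} and the overholonomicity of nearby cycles \cite{AC2}. For $\alpha=-1$, use \ref{filtration}.5. For $\alpha<-1$, the map $t\colon\gr_V^\alpha\to\gr_V^{\alpha+1}$ is bijective, because $\partial_tt$ is bijective on its source and $t\partial_t$ on its target.
\end{proof}

We can now say exactly when the localization which obstructs logarithmic overcoherence in \cite[5.4.2]{Ca4} is coherent: this happens when the module is totally wild along $Z$.

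\begin{coro}
An overholonomic $F$-module $\M$ localized along $Z$ is coherent over $\Dlog$ if and only if $\Psi_t^{\rm un}(\M t^{-\alpha})=0$ for all $\alpha\in\Z_{(p)}$.
\end{coro}

\begin{proof}
Suppose that the nearby cycles vanish. Then $V^{-1}(Q^0\M)=V^{-1}\M/V^0\M=0$. So every elementary piece $\rho^*\G\,t^\alpha$ of $Q^0\M$ has $i^!\G=0$, and $\M=V^0\M$.

Conversely, $\rho^*\M$ is coherent over $\widehat\D^{(\bullet)}_{\PP^\sharp}(Z)$ by \ref{ops}(e). If its limit is $\Dlog$-coherent, it is coherent by \ref{LD}. Then $V^c\M=\M$ for all $c$, and we apply \ref{nearby}.
\end{proof}

\subsection{$b$-functions}

\begin{theo}
Let $\PP$ be affine with local coordinates, one of which is $t$. Let $\M$ be an overholonomic $F$-module and $u\in\Gamma(\PP,V^c\M)$. There is a nonzero polynomial $b$ such that
\[
b(\theta)\,u\in t\,\Dlog\,u .
\]
Its roots can be taken congruent modulo $\Z$ to jumps of the filtration, and in particular in $\Z_{(p)}$.
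\end{theo}

\begin{proof}
Call a module \emph{good} if it is killed by a nonzero polynomial in $\theta$ with such roots. For every $n$, the module $V^c\M/t^nV^c\M$ is good by \ref{filtration}, since $t^nV^c\M\supset V^{\max(c,0)+n}\M$.

The modules $\NN=\Dlog u$ and $\mathcal W=V^c\M/\NN$ are coherent. So $\mathcal W$ comes from a coherent module over some $\widehat\D^{(m)}_{\PP^\sharp,\Q}$. This ring has noetherian sections and $\Dlog$ is flat over it \cite{Be1,Ca1}. Hence the kernels of the powers of $t$ on $\mathcal W$ stabilize. For large $n$, the module $\ker(t|\mathcal W)$ then injects into $\mathcal W/t^n\mathcal W$, and is therefore good.

The snake lemma gives an exact sequence
\[
\ker(t|\mathcal W)\to\NN/t\NN\to V^c\M/tV^c\M,
\]
whose first map shifts $\theta$ by $1$. Thus $\NN/t\NN$ is good.
\end{proof}

\end{document}
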